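\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\def\R{\mathbb R}
\def\cav{\mathrm{cav}\,}
\def\vol{\mathrm{vol}}
\def\mcR{\mathcal R}
\def\mcM{\mathcal M}
\def\mcE{\mathcal E}
\def\ve{\varepsilon}
\def\eproof{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{The Exponent of the Error Term in Repeated Games with Incomplete Information}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The value $v_k(p)$ of a finite $k$-stage repeated game with incomplete information on one side converges to $(\cav u)(p)$, and the error term $e_k(p)=v_k(p)-(\cav u)(p)$ is $O(k^{-1/2})$. It is shown that in every such game, and at every prior, the error term has an exact exponent: $e_k(p)+1/k=k^{-\alpha+o(1)}$ for some $1/2\le\alpha\le1$. Nothing is assumed about the number of states or about $u$. The exponent can be computed to any precision from rational data. In contrast with finite stochastic games, it need not be rational: there is a game with five states whose error term is $k^{-(2\sqrt6-4)+o(1)}$, and the irrational exponents are dense in $[1/2,1]$.
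\end{abstract}

\section{Introduction}

In a zero-sum repeated game with incomplete information on one side, the informed player profits from his information by moving the martingale of his opponent's posteriors. Aumann and Maschler \cite{AM} proved that the value $v_k(p)$ of the $k$-stage game converges to $(\cav u)(p)$. They bounded the {\em error term} $e_k(p)=v_k(p)-(\cav u)(p)$ by means of the variation of this martingale, and obtained $e_k(p)\le C/\sqrt k$. Neyman \cite{Ney} bounded $C$ in terms of the entropy of $p$, and showed that the resulting dependence on the number of states is of the best possible order. Sandomirskiy \cite{San14} treated countably many states.

These bounds describe the worst game. In a given game the error term can be much smaller, and its true order has been studied since Zamir \cite{Zam}, who gave examples and sufficient conditions for the orders $1/\sqrt k$, $(\log k)/k$, and $1/k$. For special classes of games with $u\equiv0$, Mertens and Zamir \cite{MZ} and De Meyer \cite{DM} identified the limit of $\sqrt k\,e_k$, and Sandomirskiy \cite{San18} gave sufficient conditions for $e_k=O(1/k)$ and for the order $1/\sqrt k$. See \cite{MP} for the analogous fast and slow rates in approachability.

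For finite stochastic games there is a general answer. Bewley and Kohlberg \cite{BK} proved that the discounted value is semialgebraic, so its distance from the limit either vanishes or is asymptotic to a multiple of a rational power. With incomplete information the state variable ranges over a simplex, and their argument does not apply. To our knowledge it was not known whether the error term of a general game has a definite polynomial order.

The main result of this paper is that it always does. We also show that the exponent is computable, and that it can be irrational. Thus the existence of an exponent carries over from the Bewley--Kohlberg theory, whereas its rationality does not.

The proof shows that the discounted value can be approximated by semialgebraic functions, with an arbitrarily small polynomial error, if one allows the horizon to be multiplied by an arbitrarily small power of itself. Several of the tools are borrowed. Upper bounds by supersolutions of the recursive equation are used, e.g., in \cite{San18}. Our charts are in the spirit of the Yomdin--Gromov parametrization; see \cite{YC}. We also use Macbeath regions \cite{ELR} and a variant of the universal and entropic barriers \cite{NN,BE}. A related result in another model is due to Lattimore \cite{Lat}, who used a logarithmic barrier to characterize the $\limsup$ of the regret exponent in partial monitoring.

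\section{The results}

A finite repeated game with incomplete information on one side is specified by finite sets $X$ of states and $I,J$ of actions, an $I\times J$ matrix $G^x$ for each $x\in X$, and a prior $p\in\Delta(X)$. The state $x$ is drawn according to $p$ and is told only to player 1 (P1), the maximizer. At each stage $t$, P1 and player 2 (P2) simultaneously choose $i_t\in I$ and $j_t\in J$. The actions are then announced, but the payoff $G^x_{i_t,j_t}$ is not.

Let $v_k(p)$ be the value when the payoffs of the first $k$ stages are averaged. For a real number $n\ge0$, let $\bar v_n(p)$ be the value when stage $t$ has weight $\lambda(1-\lambda)^{t-1}$, where $\lambda=1/(n+1)$. Let $u(q)$ be the value of the matrix game $\sum_xq(x)G^x$, and let $\cav u$ be its least concave majorant. Set
\[e_k(p)=v_k(p)-(\cav u)(p),\qquad \bar e_n(p)=\bar v_n(p)-(\cav u)(p).\]
These numbers are nonnegative, and are $O(k^{-1/2})$ and $O(n^{-1/2})$, respectively \cite{AM,MSZ}. With the convention $\log0=-\infty$, we have

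\begin{theorem}\label{t1}
For every finite game and every prior $p$, the limit
\[\alpha(p)=\lim_{n\to\infty}\frac{-\log\bar e_n(p)}{\log n}\]
exists in $[1/2,\infty]$, and
\[e_k(p)+\frac1k=k^{-\min(\alpha(p),1)+o(1)}\quad\mbox{as }k\to\infty.\]
\end{theorem}

The term $1/k$ is the weight of a single stage. It accounts for the last stage, at which P1 can use his information with impunity, and which has no counterpart in the discounted game. If $\alpha(p)<1$, then simply $e_k(p)=k^{-\alpha(p)+o(1)}$.

The proof is effective, and yields

\begin{theorem}\label{t2}
There is an algorithm that, given a game with rational payoffs, a rational prior $p$, and a rational $\ve>0$, returns a rational number within $\ve$ of $\min(\alpha(p),1)$.
\end{theorem}

The classical examples have exponent $1/2$ or $1$, and the analogy with stochastic games suggests that the exponent should at least be rational. This is false.

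\begin{theorem}\label{t3}
For all integers $a,b$ with $b+2\le a\le2b-4$ there is a finite game with five states such that, at the uniform prior $p$,
\[\alpha(p)=\frac a2\left(\sqrt{\frac b{b-2}}-1\right).\]
\end{theorem}

These numbers are irrational, because $b(b-2)=(b-1)^2-1$ is not a square. They lie in $(1/2,1)$ and are dense in this interval. For $a=8$ and $b=6$ the exponent is $2\sqrt6-4=0.8989\ldots$

\section{Proofs}

We may assume that $m:=|X|-1\ge1$, and we regard $\Delta=\Delta(X)$ as a simplex with nonempty interior in $\R^m$. Except in the proof of Theorem \ref{t3}, we normalize $|G^x_{i,j}|\le1$. The Euclidean norm is denoted $|\cdot|$. The letters $C,c$ denote positive constants that may change from line to line, and $c_0,\ldots,c_4$ are positive integers that depend only on $m$.

\subsection{Certificates.}

A {\em splitting} of $q\in\R^m$ is a finitely supported probability $\mu$ on $\R^m$ with barycenter $q$. We write $\mu[f]=\int f\,d\mu-f(q)$, which is nonnegative when $f$ is convex. For $q\in\Delta$ and $\sigma\in\Delta(I)^X$ put
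\[g(q,\sigma)=\min_j\sum_{x,i}q(x)\sigma^x(i)G^x_{i,j},\]
and let the splitting $\mu_{q,\sigma}$ be the law of P2's posterior after one stage. Define
\[\mcR f(q)=\max_\sigma\{g(q,\sigma)-\mu_{q,\sigma}[f]\}.\]
The map $f\mapsto\mcR f(q)$ is convex. If $f$ is $K$-Lipschitz, then $\mcR f$ is $C(1+K)$-Lipschitz on $\Delta$. Indeed, $\int f\,d\mu_{q,\sigma}=\sum_i\hat f\big((q(x)\sigma^x(i))_{x\in X}\big)$, where $\hat f$ is the positively homogeneous extension of $f|_\Delta$.

We use the following standard facts \cite[Chapter V]{MSZ}, \cite{Sor}. The functions $v_k$ and $\bar v_n$ are concave, and are $1$-Lipschitz for the $\ell_1$ norm. P1 has optimal strategies that ignore P2's moves. Finally, $\bar v_n$ is the fixed point of the monotone contraction $f\mapsto\max_\sigma\{\lambda g+(1-\lambda)\int f\,d\mu_{q,\sigma}\}$. Equivalently, $\bar v_n=\mcR(-n\bar v_n)$.

Let $D_0(y)=C_0(1+|y|)$, where $C_0$ is a large integer depending on $m$.

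\begin{lemma}\label{lcert}
If $\ell$ is affine, $\Phi\ge0$ is convex on $\R^m$, and
\begin{equation}\label{cert}
\mcR(n\Phi)+\Phi\le\ell\quad\mbox{on }\Delta,
\end{equation}
then $\bar v_n\le\ell$ on $\Delta$. Conversely, for every $p$ there is such a pair with $\ell(p)=\bar v_n(p)$, $|\ell|\le1$ on $\Delta$, and $\Phi\le D_0$.
\end{lemma}

{\em Proof.} Inequality (\ref{cert}) says that the contraction does not increase $\ell-\Phi$. Hence $\bar v_n\le\ell-\Phi$. For the converse, let $\ell$ be the affine function whose value at each vertex $x$ is the payoff guaranteed in state $x$ by an optimal strategy of P2 at $p$. Put $\Phi=\ell-\bar v_n$ on $\Delta$, and extend it by $\Phi(y)=\min_{q\in\Delta}(\Phi(q)+C|y-q|)$. \eproof

The function $\Phi$ need not be semialgebraic. Our aim is to replace the existence of $\Phi$ by a semialgebraic condition on $n$ and $\ell$.

\subsection{A local alternative.}

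A semialgebraic set has {\em complexity} at most $d$ if it lies in a space of dimension at most $d$ and is a Boolean combination of at most $d$ polynomial inequalities of degree at most $d$. The complexity of a map is that of its graph. An object is called {\em tame} if its complexity is bounded independently of the real parameters of the construction. This bound, and the constants attached to it, may depend on the fixed integers and on the complexity of the input. We use the following facts; see \cite{BCR}, and \cite{YC} for (S3).

\begin{itemize}
\item[(S1)] First-order definitions preserve tameness, and choices can be made tamely. The sets of complexity at most $d$ form a semialgebraic family, so a first-order formula may quantify over them.
\item[(S2)] A tame function is $C^2$ outside a closed tame null set, and has boundedly many intervals of monotonicity on each line. In particular, $\int_S|\partial_if|\le C\sup|f|$ for a tame $f$ on a tame open set $S\subset[-1,1]^m$.
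\item[(S3)] If $S\subset[-1,1]^m$ is tame, then the set of $s\in S$ with $s+[-\ve,\ve]^m\not\subset S$ has volume at most $C\ve$.
\item[(S4)] A positive semialgebraic function of $n$ is asymptotic, as $n\to\infty$, to $An^{-a}$ with $A>0$ and $a$ rational.
\end{itemize}

A map $\phi$ from an open subset of $\R^m$ to $\R^m$ is {\em triangular} if, after a permutation of the coordinates of the target,
\[\phi_j(s)=a_j(s_1,\ldots,s_{j-1})+w_js_j,\qquad 1\le j\le m,\]
where the $a_j$ are $C^2$ and the {\em widths} $w_j$ are positive constants. It is injective, with Jacobian of absolute value $w_1\cdots w_m$. Let $H(t)=\min(|t|,t^2)$. The {\em cost} of a vector $v$ at $q=\phi(s)$ is
\[\beta_q(v)=\sum_jw_jH(\xi_j),\qquad\mbox{where }\xi=\phi'(s)^{-1}v.\]
For $M\ge2$, an {\em $M$-box} is a triangular map on $(-2,2)^m$ with
\[|\partial_ia_j|\le Mw_i,\qquad|\partial_i\partial_ka_j|\le M\min(w_i,w_k).\]
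Its {\em core} is $\phi([-1,1]^m)$. The next lemma says that $\beta$ measures how convex a Lipschitz function can be throughout the core.

\begin{lemma}\label{lbox}
There is $c_0$ such that the following holds for every $M$-box, with core $Q$.
\begin{itemize}
\item[(a)] There is a convex $M^{c_0}$-Lipschitz $C^2$ function $\psi$ on $\R^m$ such that $\mu[\psi]\ge\int\beta_q(y-q)\,d\mu(y)$ for every $q\in Q$ and every splitting $\mu$ of $q$.
\item[(b)] For every $1$-Lipschitz function $f$ on $\R^m$ there is $q\in Q$ such that $\mu[f]\le M^{c_0}\int\beta_q(y-q)\,d\mu(y)$ for every splitting $\mu$ of $q$.
\end{itemize}
\end{lemma}

{\em Proof.} Here all constants depend only on $m$. Fix a smooth $\tau:\R\to(-2,2)$ that is the identity on $[-1,1]$ and has $\tau'=0$ outside $[-2,2]$. Replace $a_j(s)$ by $a_j(\tau(s_1),\ldots,\tau(s_{j-1}))$. Then $\phi$ becomes a diffeomorphism of $\R^m$, and $\phi$ and $\phi'$ are unchanged on $[-1,1]^m$. The derivative bounds hold with $CM$ in place of $M$, and $\partial_i\partial_ka_j=0$ unless $|s_i|,|s_k|\le2$. With $\chi(t)=\sqrt{1+t^2}$, it follows that
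\begin{equation}\label{hess}
|a_j''(s)(\delta,\delta)|\le CM\sum_{i<j}w_i\chi''(s_i)\delta_i^2\qquad(s,\delta\in\R^m).
\end{equation}

Let $q=\phi(s)$, $q+v=\phi(s+\delta)$, and $\xi=\phi'(s)^{-1}v$. Put
\[b_i=w_i\big(\chi(s_i+\delta_i)-\chi(s_i)-\chi'(s_i)\delta_i\big)\ge0.\]
By (\ref{hess}) and Taylor's formula, the $j$-th coordinate of
\[\phi'(s)(\xi-\delta)=\phi(s+\delta)-\phi(s)-\phi'(s)\delta\]
is at most $CM\sum_{i<j}b_i$ in absolute value. The matrix $\phi'(s)\,\mathrm{diag}(w)^{-1}$ is lower triangular, with unit diagonal and entries bounded by $CM$. Inverting it gives, for some $\Lambda=M^C$,
\begin{equation}\label{tri}
w_j|\xi_j|\le\Lambda|v|,\qquad w_j|\xi_j-\delta_j|\le\Lambda\sum_{i<j}b_i.
\end{equation}

Put $\omega_j=(4\Lambda)^{m-j}$ and $\psi(\phi(s))=\sum_j\omega_jw_j\chi(s_j)$. By (\ref{tri}), $\psi$ is $M^C$-Lipschitz. Moreover,
\[\psi(q+v)-\psi(q)-\nabla\psi(q)\cdot v=\sum_j\omega_jb_j+\sum_j\omega_jw_j\chi'(s_j)(\delta_j-\xi_j),\]
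and by (\ref{tri}) the last sum is at most $\frac12\sum_j\omega_jb_j$ in absolute value. Hence $\psi$ is convex.

If $q\in Q$, then $b_j$ is within a constant factor of $w_jH(\delta_j)$. As $H$ is $2$-Lipschitz, (\ref{tri}) gives
\[w_j|H(\xi_j)-H(\delta_j)|\le C\Lambda\sum_{i<j}w_iH(\delta_i).\]
By induction on $j$, the sum $\sum_jb_j$ is within a factor $M^C$ of $\beta_q(v)$. Therefore $\mu[\psi]$ is within a factor $M^C$ of $\int\beta_q(y-q)\,d\mu(y)$, and a multiple of $\psi$ satisfies (a).

For (b), note that $f\circ\phi$ is $CMw_j$-Lipschitz in $s_j$, while $\psi\circ\phi$ increases in $|s_j|$ at a rate of at least $w_j/\sqrt2$ when $|s_j|\ge1$. So for $C'$ large, projecting each $s_j$ onto $[-1,1]$ does not increase $C'M\psi-f$. This function therefore attains its minimum over $\R^m$ at some $q\in Q$, and there $\mu[f]\le C'M\mu[\psi]$. \eproof

\begin{lemma}\label{lchart}
There is $c_1$ with the following property. Fix an integer $b\ge1$. If $L$ is sufficiently large and $E\subset[-1,1]^m$ is tame with $\vol\,E\ge L^{-b}$, then there are boundedly many tame triangular maps, defined on open subsets of $(-1,1)^m$, that satisfy
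\[|\partial_ia_j|\le L^{c_1}w_i,\qquad w_1\cdots w_m\le L^{c_1}\vol\,E,\]
and whose images cover $E$ up to a set of volume $\vol\,E/L$.
\end{lemma}

{\em Proof.} We use induction on $m$, the case $m=0$ being trivial. We discard boundedly many parts of $E$, each of volume at most $C\vol\,E/L^2$.

Assume that $E$ is open. For $y\in E$, let $l_i(y)$ be the length of the maximal interval in $E$ that contains $y$ and is parallel to the $i$-th axis. Discard the points with $\min_il_i<L^{-b-2}$. The remaining points fall into boundedly many classes, in each of which $w/L<l_i=\min_kl_k\le w$ for a fixed $i$ and a fixed $w\le2$. Consider one class, say with $i=m$, and write $y=(y',y_m)$.

By (S2), up to a null set the class is a bounded union of tame sets $P$ on which the lower end of the maximal vertical interval through $y$ is given by a $C^2$ function $f(y')$. On $P$ we have $0<y_m-f(y')<w$. Let $\Lambda$ be a line that meets $P$ and is parallel to the $k$-th axis, $k<m$. By (S2), $\int_{P\cap\Lambda}|\partial_kf|\le Cw$, whereas $E\cap\Lambda$ has length at least $w/L$. So the part of $P\cap\Lambda$ on which $|\partial_kf|>L^3$ has at most $C/L^2$ times the length of $E\cap\Lambda$. By Fubini's theorem we may discard these points, for every $k<m$.

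Let $E'\subset\R^{m-1}$ be the projection of what remains of $P$. Then $w\,\vol\,E'\le L\,\vol\,E$. If $\vol\,E'<L^{-b-2}$, discard this piece. Otherwise apply the induction hypothesis to $E'$, with $L^3$ in place of $L$. The part of $P$ above the uncovered part of $E'$ has volume at most $\vol\,E/L^2$. Restrict each of the resulting maps $\tilde\phi$ to the interior of $\tilde\phi^{-1}(E')$, and put
\[\phi(s',s_m)=\big(\tilde\phi(s'),\,f(\tilde\phi(s'))+ws_m\big),\qquad|s_m|<1.\]
These maps have the required properties with $c_1(m)=3c_1(m-1)+4$. \eproof

A {\em system of moves} is a set of triples $(q,\mu,r)$, where $q\in[-1,1]^m$, $\mu$ is a splitting of $q$ with at most $|I|$ atoms, and $r\in\R$. A convex function $f$ {\em controls} the point $q$ if $r\le\mu[f]$ for every move $(q,\mu,r)$ at $q$. An {\em $M$-trap} is an $M$-box such that at every point $q$ of its core there is a move with
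\[r>M^{c_0}\int\beta_q(y-q)\,d\mu(y).\]
By Lemma \ref{lbox}(b), there is no trap if some $1$-Lipschitz convex function controls every point. The following is an approximate converse, which requires only the absence of traps of bounded complexity.

\begin{proposition}\label{plocal}
There is $c_2$ with the following property. For all positive integers $d$ and $b$ there is an integer $d'$ such that, for $M$ sufficiently large, if a system of moves of complexity at most $d$ has no $M$-trap of complexity at most $d'$, then some convex $M^{c_2}$-Lipschitz $C^2$ function controls every point outside a set of volume $M^{-b}$.
\end{proposition}

{\em Proof.} Write $M=L^{c_1}$ and $\theta=1/(ML)$. Let $E\subset[-1,1]^m$ be tame, with $\vol\,E\ge M^{-b}$. We construct a tame set $E^+\subset E$ with $\vol\,E^+\le\vol\,E/\sqrt L$, and a convex function that controls $E\setminus E^+$.

Let $\phi:S\to\R^m$ be one of the maps given by Lemma \ref{lchart}, with cost $\beta$. By (S2), applied to the functions $\partial_ia_j$, and by the symmetry of second derivatives, the inequalities
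\[|\partial_i\partial_ka_j|\le M\theta^{-1}\min(w_i,w_k)\]
hold outside a subset of $S$ of volume $C\theta$. Let $S_1$ be the set of those $s^0$ for which the cube $s^0+[-2\theta,2\theta]^m$ lies in $S$ and these inequalities hold throughout it. By (S3), $\vol(S\setminus S_1)\le C\theta$. For $s^0\in S_1$, the map $s\mapsto\phi(s^0+\theta s)$ is a tame $M$-box with widths $\theta w_j$. Its cost lies between $\beta$ and $\beta/\theta$.

Let $S_2$ be the set of $s\in S_1$ such that some move at $q=\phi(s)$ satisfies
\[r>\theta^{-1}M^{c_0}\int\beta_q(y-q)\,d\mu(y).\]
This set is tame. If it contained a cube $s^0+[-\theta,\theta]^m$, the corresponding box would be a tame trap. So it contains no such cube, and $\vol\,S_2\le C\theta$ by (S3).

Cover $S_1$ by at most $C\theta^{-m}$ cubes $s^0+[-\theta,\theta]^m$ with $s^0\in S_1$. Add the functions that Lemma \ref{lbox}(a) provides for the corresponding boxes, and multiply the sum by $\theta^{-1}M^{c_0}$. The result controls $\phi(S_1\setminus S_2)$. Do this for each $\phi$, add the functions, and let $E^+$ be the tame set $E\setminus\bigcup_\phi\phi(S_1\setminus S_2)$. Then
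\[\vol\,E^+\le(1/L+C\theta M)\,\vol\,E\le\vol\,E/\sqrt L.\]

Start with $E=[-1,1]^m$ and repeat. After at most $2c_1b+1$ rounds the volume is below $M^{-b}$. All the boxes considered have complexity bounded by some $d'$ that depends only on $d$ and $b$ (and $m,|I|$). Since $\theta\ge M^{-2}$, the sum of all the functions constructed is $M^{c_2}$-Lipschitz, with $c_2=2c_0+2m+3$. \eproof

\subsection{From local to global.}

For $N\ge2$, an {\em $N$-wall} is a convex function $D$ on $\R^m$ with $D_0/N\le D\le D_0$. Given $D$ and $z\in\R^m$, let
\[B_z=\{h:\ D(z+h)\le2D(z)\mbox{ and }D(z-h)\le2D(z)\},\]
and let $\|\cdot\|_z$ be the norm with unit ball $B_z$. We need two consequences of convexity.

\begin{itemize}
\item[(B1)] If $f$ is convex and $0\le f\le D$, then its subgradients at points of $z+\frac12B_z$ have dual norm at most $4D(z)$ with respect to $\|\cdot\|_z$.
\item[(B2)] If $y\in z+\frac14B_z$, then $\frac34D(z)\le D(y)\le\frac54D(z)$ and $\frac14B_z\subset B_y\subset5B_z$.
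\end{itemize}
(For the last inclusion, write $z\pm\frac15h=\frac15(y\pm h)+\frac45(z-\frac14(y-z))$.)

By John's theorem there is a linear map $A_z$ with $A_z[-1,1]^m\subset B_z\subset mA_z[-1,1]^m$. Given $0<\kappa\le1/16$, put $U_z=z+\kappa A_z[-1,1]^m$. For a splitting $\mu$ of $q\in U_z$, put
\[J_z(\mu)=\mu[D]+64D(z)\int H(\|y-q\|_z)\,d\mu(y).\]

\begin{lemma}\label{lglue}
Let $D$ be an $N$-wall and let $K\ge1$. For each $z\in\Delta$ let $\psi_z$ be a convex $C^2$ function that is $KD(z)$-Lipschitz for $\|\cdot\|_z$. Then there are a finite set $Z\subset\Delta$ and a convex function $\Psi$ such that the sets $U_z$, $z\in Z$, cover $\Delta$ and have total volume at most $CN^m$,
\[0\le\Psi\le CK\kappa^{-m}(\log N)^2D,\]
and $\mu[\Psi]\ge\mu[\psi_z]+J_z(\mu)$ for every $z\in Z$ and every splitting $\mu$ of a point of $U_z$. The constant $C$ depends only on $m$.
\end{lemma}

{\em Proof.} Let $W=\{D\le2\max_\Delta D_0\}$. This set contains $z+B_z$ for every $z\in\Delta$, and has volume at most $CN^m$. We first construct a convex function $F$ with $0\le F\le C(\log N)^2D$ such that, for every $h$ and in the sense of distributions,
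\begin{equation}\label{barrier}
\partial_h^2F(y)\ge cD(y)\|h\|_y^2\quad\mbox{on }W.
\end{equation}

Let $D^*$ be the Legendre transform of $D$; it is infinite for $|\xi|>C_0$. For $\eta>0$ define the smooth convex function
\[F_\eta(y)=\eta\log\int\exp\big((\xi\cdot y-D^*(\xi))/\eta\big)\,d\xi.\]
Fix $y$. The function $f(\xi)=D(y)+D^*(\xi)-\xi\cdot y$ is convex, with minimum $0$. Put $S=\{f\le\eta\}$. By convexity, $\vol\{f\le t\eta\}\le t^m\vol\,S$ for $t\ge1$, so $\int e^{-f/\eta}$ is within a constant factor of $\vol\,S$. In particular, $F_\eta\le D+C\eta$.

The derivative $\partial_h^2F_\eta(y)$ is $1/\eta$ times the variance of $\xi\cdot h$ under the probability density proportional to $e^{-f/\eta}$. This density is at least $c/\vol\,S$ on the convex set $S$. Hence the variance is at least $c$ times the square of the length of the interval $\{\xi\cdot h:\xi\in S\}$.

Suppose now that $\eta/8<D(y)<\eta/2$. For $|\xi|\le C_0/N$ we have $D^*(\xi)\le0$ and $|\xi\cdot y|\le D(y)$, so $\xi\in S$. Thus $F_\eta(y)\ge-C\eta\log N$. Let $\|h\|_y=1$; changing the sign of $h$ if necessary, $D(y+h)=2D(y)$. Then $D(y+th)\ge(1+t)D(y)-\eta$ for all real $t$: for $t\ge1$ by convexity, and for $t\le1$ because the right side is negative. By the Hahn--Banach theorem there is $\xi\in S$ with $\xi\cdot h=D(y)$. As $0\in S$, we obtain $\partial_h^2F_\eta(y)\ge cD(y)$.

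For $C'$ large, the convex function $\big(F_\eta+C'(D-\eta/16)\log N\big)_+$ vanishes where $D\le\eta/32$, and is therefore at most $CD\log N$ everywhere. It is positive where $\eta/8<D<\eta/2$. Let $F$ be the sum of these functions over the powers $\eta$ of $2$ between $C_0/N$ and $16\max_\Delta D_0$. Then (\ref{barrier}) holds.

Next let $\rho=\kappa/(21m)$, and choose a maximal set $Z\subset\Delta$ for which the sets $z+\rho B_z$ are disjoint. If $q+\rho B_q$ meets $z+\rho B_z$, then $B_q\subset20B_z$ by (B2), so $q\in U_z$. Thus the sets $U_z$ cover $\Delta$, and their total volume is at most $C\vol\,W$. By (B2) and a comparison of volumes, each point lies in at most $C\kappa^{-m}$ of the sets $z+\frac14B_z$, $z\in Z$.

Normalize $\psi_z(z)=0$. Choose smooth functions $0\le\chi_z\le1$, equal to $1$ on $z+\frac18B_z$ and supported in $z+\frac14B_z$, whose first two derivatives are bounded by $C$ with respect to $\|\cdot\|_z$. On the support, $|\chi_z\psi_z|\le CKD$ and
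\[\partial_h^2(\chi_z\psi_z)\ge\chi_z\partial_h^2\psi_z-CKD(y)\|h\|_y^2.\]
Put
\[\Psi=D+\sum_{z\in Z}\chi_z\psi_z+C''K\kappa^{-m}(F+D).\]
For $C''$ large, $\Psi\ge0$, the function $\Psi-D$ is convex, and on $z+\frac18B_z$ we have
\[\partial_h^2(\Psi-D-\psi_z)\ge10^4KD(z)\|h\|_z^2.\]

Fix $q\in U_z$, and put $r=\|y-q\|_z$. Let $b(y)$ and $b_\psi(y)$ be the excesses of $\Psi-D$ and of $\psi_z$ over supporting affine functions at $q$. For $r\le1/16$ we have $b\ge b_\psi+5000KD(z)r^2$. For $r>1/16$, convexity gives $b\ge300KD(z)r$, whereas $b_\psi\le2KD(z)r$. In both cases $b\ge b_\psi+64D(z)H(r)$. Integrating with respect to $\mu$ completes the proof. \eproof

We can now prove the approximation result.

\begin{proposition}\label{papprox}
There is $c_4$ such that for every positive integer $T$ there is a semialgebraic function $h_T(n,p)$ that satisfies, for all sufficiently large $n$ and all $p\in\Delta$,
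\[\bar v_{n^{1+c_4/T}}(p)-n^{-T}\le h_T(n,p)\le\bar v_n(p).\]
\end{proposition}

{\em Proof.} Put $M=n^{1/T}$, $\kappa=1/M$, $R=T^2+1$, and $N=M^R$. Put also $c_3=c_2+m+2$, $c_4=c_3+1$, and $b=m(2R+T+c_3+2)$.

\smallskip
{\em The definition of $h_T$.} Let $\ell$ be affine with $|\ell|\le1$ on $\Delta$. Starting from $D_0$, we try to construct tame walls $D_1,\ldots,D_R$. Suppose that $D=D_l$ has been constructed, and choose the maps $A_z$ semialgebraically. For $z\in\Delta$ and $0\le t\le D(z)$, let $\mcM(z,t)$ consist of the triples
\[\left(q,\ \mu_{q,\sigma},\ \frac{g(q,\sigma)-\ell(q)+t-nJ_z(\mu_{q,\sigma})}{nD(z)}\right),\qquad q\in U_z\cap\Delta,\quad\sigma\in\Delta(I)^X.\]
Written in the affine coordinates in which $U_z$ is $[-1,1]^m$, this is a system of moves. Its complexity is bounded by some $d$ that does not depend on $n,\ell,z,t$. Let $d'$ be given by Proposition \ref{plocal} for $d$ and $b$. Call $t$ {\em free at $z$} if $\mcM(z,t)$ has no $M$-trap of complexity at most $d'$. This is a first-order condition, and every smaller nonnegative $t$ is then free as well.

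If $0$ is not free at some $z\in\Delta$, we reject $\ell$. Otherwise let $t(z)$ be the supremum of the values that are free at $z$. Let $D_{l+1}$ be the largest convex function on $\R^m$ such that
\[D_{l+1}\le D\ \mbox{ on }\R^m,\qquad D_{l+1}(z)\le t(z)+4\kappa D(z)\ \mbox{ for }z\in\Delta.\]
Then $\kappa D_l\le D_{l+1}\le D_l$, so every $D_l$ is an $N$-wall. By Carath\'eodory's theorem and (S1), $D_{l+1}(y)$ is semialgebraic jointly in $(n,\ell,y)$.

We accept $\ell$ if it is not rejected at any of the $R$ steps. Let $h_T(n,p)$ be the infimum of $\ell(p)$ over all accepted $\ell$. This function is semialgebraic.

\smallskip
{\em The right inequality.} Let $(\ell,\Phi)$ be given by the second part of Lemma \ref{lcert}. We show by induction that $\ell$ is not rejected and that $\Phi\le D_l$.

Suppose that $\Phi\le D=D_l$, and fix $z\in\Delta$. By (B1) there is a convex function $\Phi_z$, which is $4D(z)$-Lipschitz for $\|\cdot\|_z$, and agrees with $\Phi$ on $z+\frac12B_z$. Let $q\in U_z$, and let $b_D$ be the excess of $D$ over a supporting affine function at $q$. If $y\notin z+\frac12B_z$, then $r=\|y-q\|_z\ge1/4$, and by (B1),
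\[\Phi(y)-\Phi_z(y)\le D(y)+4D(z)r\le b_D(y)+D(z)(2+8r)\le b_D(y)+64D(z)H(r).\]
Hence $\mu[\Phi]\le\mu[\Phi_z]+J_z(\mu)$ for every splitting $\mu$ of $q$.

Put $t=\min_{U_z}\Phi$. By (\ref{cert}) and the last inequality, $\Phi_z/D(z)$ controls every point of $\mcM(z,t)$. This function is $1$-Lipschitz in the coordinates of the cube. So there is no trap, and $t$ is free at $z$. By (B1), $t\ge\Phi(z)-4\kappa D(z)$. Thus $\ell$ is not rejected at this step, and $\Phi\le D_{l+1}$. We conclude that $h_T(n,p)\le\ell(p)=\bar v_n(p)$.

\smallskip
{\em The left inequality.} Let $\ell$ be accepted. Fix $l<R$ and write $D=D_l$. The value $t'(z)=(t(z)-\kappa D(z))_+$ is free at $z$. Apply Proposition \ref{plocal} to $\mcM(z,t'(z))$, multiply the resulting function by $D(z)$, and return to the original coordinates. We obtain a convex $C^2$ function $\psi_z$, which is $CM^{c_2+1}D(z)$-Lipschitz for $\|\cdot\|_z$, such that
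\[g(q,\sigma)-\ell(q)+t'(z)\le n\big(\mu_{q,\sigma}[\psi_z]+J_z(\mu_{q,\sigma})\big)\]
for all $\sigma$ and all $q\in U_z\cap\Delta$ outside a set of volume $M^{-b}\vol\,U_z$. By (B1) and (B2), for $q\in U_z$,
\[D_{l+1}(q)\le t(z)+8\kappa D(z)\le t'(z)+12\kappa D(q).\]
Lemma \ref{lglue} therefore gives a convex function $\Psi_l$ with $0\le\Psi_l\le M^{c_3}D_l$ such that
\[\mcR(n\Psi_l)\le\ell-D_{l+1}+12\kappa D_l\]
on $\Delta$, outside a set of volume $CM^{-b}N^m$.

A convex function between $0$ and $KD_0$ is $KC_0$-Lipschitz. So both sides of the last inequality are $CnM^{c_3}$-Lipschitz. Every point of $\Delta$ is within distance $CNM^{-b/m}$ of a point of $\Delta$ at which the inequality holds. By the choice of $b$, the resulting error is at most $CM^{-R-2}\le\kappa D_l$. Hence
\begin{equation}\label{level}
\mcR(n\Psi_l)\le\ell-D_{l+1}+13\kappa D_l\quad\mbox{everywhere on }\Delta.
\end{equation}

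Finally we average over the levels. Let $\omega_0,\ldots,\omega_{R-1}$ be the probability vector with $\omega_{l-1}=14\kappa\,\omega_l$. Put $n'=nM^{c_4}=n^{1+c_4/T}$ and $\Phi=M^{-c_4}\sum_l\omega_l\Psi_l$. Then $0\le\Phi\le\kappa\sum_l\omega_lD_l$. By (\ref{level}) and the convexity of $\mcR$, on $\Delta$ we have
\[\mcR(n'\Phi)+\Phi\le\ell+\sum_l\omega_l(14\kappa D_l-D_{l+1})\le\ell+(14\kappa)^RD_0\le\ell+n^{-T},\]
because the sum telescopes. Lemma \ref{lcert} gives $\bar v_{n'}\le\ell+n^{-T}$. \eproof

\subsection{Proofs of the theorems.}

{\em Proof of Theorem \ref{t1}.} Fix $p$, and omit it from the notation. Put $f_T(n)=h_T(n,p)-(\cav u)(p)+2n^{-T}$. By Proposition \ref{papprox}, for large $n$,
\[\bar e_{n^{1+c_4/T}}+n^{-T}\le f_T(n)\le\bar e_n+2n^{-T}.\]
By (S4), $f_T(n)\sim An^{-\alpha_T}$ with $\alpha_T$ rational. Let $\underline\alpha$ and $\overline\alpha$ be the $\liminf$ and the $\limsup$ of $-\log\bar e_n/\log n$. Then
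\begin{equation}\label{sandwich}
\min(\overline\alpha,T)\le\alpha_T\le(1+c_4/T)\,\underline\alpha.
\end{equation}
Letting $T\to\infty$ gives $\underline\alpha=\overline\alpha$. The common value $\alpha$ is at least $1/2$, as $\bar e_n=O(n^{-1/2})$.

We pass to finite games by a Tauberian argument, in the spirit of \cite{LS}. Write $E_k=ke_k$ and $\ve_\lambda=\bar e_{1/\lambda-1}$. Given a strategy of P1 that ignores P2's moves, let $\gamma_t$ be the expected payoff at stage $t$ against a best reply, minus $(\cav u)(p)$. Condition on the first $s$ stages and use the concavity of the values. This gives
\begin{equation}\label{blocks}
\sum_{t=s+1}^{s+k}\gamma_t\le E_k,\qquad\sum_{t>s}(1-\lambda)^{t-s-1}\gamma_t\le\frac{\ve_\lambda}\lambda.
\end{equation}
For $s=0$, each inequality is an equality for a suitable strategy.

Fix $0<\alpha'<\min(\alpha,1)$, so that $\ve_\lambda\le C\lambda^{\alpha'}$ for $0<\lambda\le1$. Take a strategy that is optimal in the $k$-stage game, extended arbitrarily to later stages. Divide the stages into random blocks as follows. A block that starts after stage $s<k$ has a geometric length with parameter $\lambda_s=\min(1,3\log k/(k-s))$. We stop at the first block whose last stage $S$ is at least $k$. Then
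\[\mathbb E(S-k)\le\sum_{s<k}(1-\lambda_s)^{k-s}/\lambda_s\le1.\]
By (\ref{blocks}), the expected sum of $\gamma_t$ over a block with parameter $\lambda$ is at most $\ve_\lambda$ times its expected length. The block containing a stage $t\le k$ has parameter at most $3\log k/(k-t+1)$. Therefore
\[E_k\le C+C\sum_{t=1}^k\left(\frac{3\log k}{k-t+1}\right)^{\alpha'}\le Ck^{1-\alpha'}\log k.\]
Thus $1+E_k\le k^{1-\min(\alpha,1)+o(1)}$, which completes the proof if $\alpha\ge1$.

Let $\alpha<1$. By (\ref{blocks}), $E_j\le je_k+\max_{r\le k}E_r$ for every $j$. For a strategy that is optimal in the discounted game,
\[\ve_\lambda=\sum_{j\ge1}\lambda^2(1-\lambda)^{j-1}\sum_{t\le j}\gamma_t\le e_k+\lambda\max_{r\le k}E_r.\]
Take $\lambda=k^{-1-\delta}$ with $\delta>0$. The left side is $k^{-\alpha-\delta\alpha+o(1)}$. The last term is at most $k^{-\alpha-\delta+o(1)}$, which is negligible in comparison. Hence $e_k\ge k^{-\alpha-\delta\alpha-o(1)}$, and $\delta$ is arbitrary. \eproof

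{\em Proof of Theorem \ref{t2}.} The integers $c_0,\ldots,c_4$ and $C_0$ can be computed from $m$. The bounds $d$ and $d'$ can be computed as well, since quantifier elimination, semialgebraic choice, and cell decomposition are effective. So for rational data one can write a first-order formula with rational coefficients that defines $f_T$. The threshold beyond which Proposition \ref{papprox} holds is not needed for this. By Tarski's theorem one can decide, for each rational $r$, whether $n^rf_T(n)$ has a finite positive limit, and so one finds $\alpha_T$ by enumeration. By (\ref{sandwich}), $\min(\alpha_T,1)$ is within $c_4/T$ of $\min(\alpha,1)$. \eproof

{\em Proof of Theorem \ref{t3}.} For a mixed action $\tau$ of P2 and $q'\in\Delta$, let $\varphi(q',\tau)$ be the payoff of a best reply to $\tau$ in the matrix game $\sum_xq'(x)G^x$. Clearly,
\begin{equation}\label{up}
g(q,\sigma)\le\int\varphi(\cdot,\tau)\,d\mu_{q,\sigma}.
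\end{equation}
Also, for every splitting $\mu$ of $q$ supported in $\Delta$,
\begin{equation}\label{low}
\bar v_n(q)\ge\min_\tau\int\varphi(\cdot,\tau)\,d\mu+n\mu[\bar v_n];
\end{equation}
cf.\ \cite{Gen}. Indeed, P1 can draw $q'$ by a private state-dependent lottery with law $\mu$. By the minimax theorem he can then guarantee the first term, using a mixed action that depends only on $q'$. P2 learns at most $q'$, and $\bar v_n$ is concave.

\smallskip
{\em The game.} The states are $0,1^+,1^-,2^+,2^-$. We use the coordinates
\[\rho_i=q(i^+)+q(i^-),\qquad y_i=q(i^+)-q(i^-),\qquad i=1,2,\]
and a prime denotes the value at $q'$.

Let $z$ range over a cube, and let $f_0,f_1,\ldots$ be finitely many functions, each affine in $q'$ and affine in $z$. Then $f_0+\sum_{k\ge1}(f_k)_+$ is the function $\varphi$ of a finite game: P2 chooses a vertex of the cube, and P1 chooses which of the terms $f_k$, $k\ge1$, are paid. In particular, for a monomial $P=f_1\cdots f_e$ with factors in $\{\rho_1,\rho_2\}$, there are games
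\[[P]=z_e+\sum_{k=1}^e(f_k'z_{k-1}-z_k)_+,\qquad[-P]=-z_e+\sum_{k=1}^e(z_k-f_k'z_{k-1})_+,\]
where $z\in[0,1]^e$ and $z_0=1$. By induction on $e$, we have $[\pm P]\ge\pm P(q')$ for every $z$.

Given $q$, P2 can choose $z_k=\prod_{l\le k}\min(2f_l,1)$ in the first game and $z_k=\prod_{l\le k}(f_l/2)$ in the second. Then, for all $q'$,
\begin{equation}\label{mono}
[P]\le2^eP(q)+e\,\mcE,\qquad[-P]\le-2^{-e}P(q)+e\,\mcE,
\end{equation}
where
\[\mcE=\sum_{f\in\{\rho_1,\rho_2,y_1,y_2\}}|f'-f|\,\mathbf 1\{|f'-f|\ge|f|/2\}.\]
Similarly, the choice $\zeta=\mathrm{sign}\,y_i$ gives $-\zeta y_i'\le-|y_i|/2+\mcE$.

In our game P1 selects one of three {\em options}, and P2 simultaneously chooses an action for each of them. Option $0$ is the game $-\zeta_1y_1'-\zeta_2y_2'$. For $\{i,j\}=\{1,2\}$, option $i$ is the game in which P2 selects one of three {\em tests},
\[[\rho_j^a],\qquad|y_i'-\zeta|+[-\rho_j^b],\qquad-\zeta y_i'+[\rho_i\rho_j^2],\]
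and P1 simultaneously chooses an action for each test. All the variables $\zeta$ range over $[-1,1]$. Thus $\varphi$ is the maximum over the options, and within option $i$ it is the average over the tests, with probabilities chosen by P2.

In option $i$ we write $\delta=\rho_j^b$ and $w=\rho_i\rho_j^2$. To earn $\rho_j^a$ there, P1 must move $y_i$ by about $\delta$ at each stage while keeping $|y_i|\le w$. Over $n$ stages this forces him to leak an imbalance $|y_i|$ of about $n\delta^2/w$, whose cost he then avoids by using option $j$, and so on. The sizes of the successive imbalances obey a second-order recurrence.

Let $\xi=b-1-\sqrt{b^2-2b}$ be the smaller root of $\xi^2-(2b-2)\xi+1=0$. Then $0<\xi<1/(2b-3)$, and hence
\begin{equation}\label{param}
b+1<a(1-\xi)<2b-4.
\end{equation}
For $A>0$ put $r_l=n^{-A(1-\xi^l)}$ for $l\ge0$, and $r_\infty=n^{-A}$. Then $r_0=1$, and
\begin{equation}\label{rec}
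\frac{n\,r_l^{2b-2}}{r_{l-1}r_{l+1}}=\theta:=n^{1-(2b-4)A}\qquad(l\ge1).
\end{equation}
Let $A^*=1/(2b-4)$. We show that, for large $n$,
\[\bar v_n(p)\ge c\,r_1^a\ \mbox{ if }A>A^*,\qquad\bar v_n(p)\le C\,r_1^a\ \mbox{ if }A<A^*.\]
This gives $(\cav u)(p)=0$ and $\alpha(p)=a(1-\xi)/(2b-4)$, which is the asserted number.

\smallskip
{\em The lower bound.} Here $\theta$ is a negative power of $n$. For $l\ge1$ and $0<\ve<1$, say that $q$ is of {\em type $(l,\ve)$} if, for some $\{i,j\}=\{1,2\}$,
\[y_i=0,\quad|y_j|\le(1-\ve)\rho_j,\quad\rho_1+\rho_2\le1-\ve,\quad\frac{\rho_i}{r_{l-1}},\ \frac{\rho_j}{r_l}\in[\ve,1/\ve].\]
We prove by induction on $s\ge0$ that, for every $(l,\ve)$ and all large $n$,
\begin{equation}\label{ind}
\bar v_n(q)\ge\tfrac12\rho_j^a-C\theta^s\quad\mbox{for all $q$ of type }(l,\ve),
\end{equation}
where $C$ depends on $l,\ve,s$. The case $s=0$ is trivial.

Let $q$ be of type $(l,\ve)$, and put $Q=r_{l+1}$. Each of the numbers $\delta,w,Q,\rho_i$ is negligible in comparison with the next. Let $f(y)$ be the value of $\bar v_n$ at the point obtained from $q$ by setting $y_i=y$. The function $f$ is concave, and by symmetry it is even. If $|y|\le w/2$, the splitting of $y$ into $y\pm2\delta$ yields at least $\rho_j^a$ in each test of option $i$. By (\ref{low}),
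\[f(y)\ge\rho_j^a+\tfrac n2\big(f(y+2\delta)+f(y-2\delta)-2f(y)\big).\]
Sum this over $y=2k\delta$ with $|k|\le K=\lfloor w/(4\delta)\rfloor$. The second differences telescope, $f\le f(0)$, and by concavity
\[f(2K\delta)-f(2K\delta+2\delta)\le4\delta\,(f(0)-f(Q))/Q.\]
We obtain $f(0)\ge\rho_j^a-\vartheta(f(0)-f(Q))$, where $\vartheta=16n\delta^2/(wQ)$. By (\ref{rec}), $\vartheta\le C\theta$. Thus
\[f(0)\ge\frac{\rho_j^a+\vartheta f(Q)}{1+\vartheta}.\]

With $\kappa=\ve/2$, the point with $y_i=Q$ is the average, with weights $\kappa$ and $1-\kappa$, of the two points whose coordinates $(\rho_i,y_i,\rho_j,y_j)$ are
\[\left(\frac{2Q}\kappa,\ \frac Q\kappa,\ \rho_j,\ 0\right)\quad\mbox{and}\quad\left(\frac{\rho_i-2Q}{1-\kappa},\ 0,\ \rho_j,\ \frac{y_j}{1-\kappa}\right).\]
For some $\ve'$ depending only on $\ve$, the first is of type $(l+1,\ve')$, with $i$ and $j$ exchanged, and the second is of type $(l,\ve')$. The induction hypothesis gives $f(Q)\ge-C\theta^s$, and (\ref{ind}) follows for $s+1$.

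Taking $s$ large, we get $\bar v_n\ge r_1^a/4$ at the point $\rho_1=2/5$, $\rho_2=r_1$, $y_1=y_2=0$. The uniform prior is $1/5$ of this point plus $4/5$ of another point with $y_1=y_2=0$, at which option $0$ guarantees $0$. Hence $\bar v_n(p)\ge r_1^a/20$.

\smallskip
{\em The upper bound.} Here $\theta$ is a positive power of $n$. Put $\eta=r_1^a$. On $\R^4$ define $D=\eta\nu$, where $\nu$ is the supremum of $1$, of $|\rho_1|,|\rho_2|,|y_1|,|y_2|$, and of all the functions
\begin{equation}\label{terms}
\frac{|y_j|}{r_l}-\frac{\rho_i}{r_{l-1}},\qquad l\ge1,\quad\{i,j\}=\{1,2\}.
\end{equation}
For large $n$, $D$ is an $n^2$-wall. By (\ref{param}), $n\eta$ is a positive power of $n$, and on $\Delta$ we have $D\le\eta/r_\infty=o(r_\infty^b)$.

Let $\omega_i(q)$ be the maximum of the $y_i$-coordinate on $B_q$. Apply (\ref{terms}), with index $l+1$ and with $i,j$ exchanged, at the points $q\pm h$, where $h\in B_q$, and add the two inequalities. This gives
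\begin{equation}\label{width}
\omega_i(q)\le r_{l+1}\big(2\nu(q)+\rho_j/r_l\big)\qquad(l\ge1).
\end{equation}

Let $\chi$ be a convex $1$-Lipschitz $C^2$ function on $\R$ with $0\le\chi\le1$ and $\chi''(t)\ge c/((|t|+1/n)\log n)$ on $[-1,1]$. Its excess at $t'$ over the tangent at $t$ satisfies
\begin{equation}\label{breg}
b_\chi(t,t')\ge\frac c{\log n}\min\left(|t'-t|,\ \frac{|t'-t|^2}{|t|+1/n}\right)\qquad(|t|,|t'|\le1).
\end{equation}
In particular, $\mcE\le C(\log n)\sum_fb_\chi(f,f')+C/n$.

Apply Lemma \ref{lglue} with $\kappa=1/16$ and $\psi_z=D(z)\sum_i\chi(y_i)/\omega_i(z)$. Using (B2), we obtain a convex function $\Psi$ with $0\le\Psi\le C(\log n)^2D$ such that, for every splitting $\mu$ of $q\in\Delta$,
\[\mu[\Psi]\ge\frac15\sum_i\frac{D(q)}{\omega_i(q)}\,\mu[\chi(y_i)].\]

We claim that for every $q\in\Delta$ there is a mixed action $\tau$ such that, for all $q'\in\Delta$,
\begin{equation}\label{claim}
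\varphi(q',\tau)\le C\eta-D(q)+C\mcE+\frac n{5(\log n)^3}\sum_i\frac{D(q)}{\omega_i(q)}\,b_\chi(y_i,y_i').
\end{equation}
Given the claim, put
\[\Phi=\frac\Psi{(\log n)^3}+\frac{C'\log n}n\sum_f\chi(f),\]
with $C'$ large. Then (\ref{up}) gives $\mcR(n\Phi)+\Phi\le C\eta$ on $\Delta$, and so $\bar v_n\le C\eta$ by Lemma \ref{lcert}.

It suffices to prove (\ref{claim}) for each option separately. Below, $D,\nu,\omega_i$ are evaluated at $q$. In option $0$, P2 obtains at most $-(|y_1|+|y_2|)/2+\mcE$, which is at most $\eta-D+\mcE$. Consider option $i$. If $|y_i|\ge16w+2D$, he uses the third test, and by (\ref{mono}) obtains at most $-D+C\mcE$. If $\nu=1$ and $\rho_j\le r_1$, he uses the first test, and obtains at most $C\eta+C\mcE$.

Suppose that neither condition holds. We show that there is $l\ge1$ such that
\begin{equation}\label{key}
s:=\rho_j/r_l\ge1\qquad\mbox{and}\qquad\rho_i\omega_i\le5s^2r_{l-1}r_{l+1}.
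\end{equation}
If $\nu=1$, take $l=1$ and use (\ref{width}). If $\nu>1$, then one of the functions (\ref{terms}) exceeds $\max(1,\nu/2)$, and there are two cases.
\begin{itemize}
\item This function involves $|y_j|$, with index $l$. Then $s\ge1$, $\nu\le2s$, and $\rho_i\le sr_{l-1}$, so (\ref{width}) gives (\ref{key}).
\item It involves $|y_i|$. Then $r_\infty\nu/2\le|y_i|<16w+2\eta\nu$. Hence $\nu\le64\rho_j^2/r_\infty\le(\rho_j/r_1)^2$, because $\eta=o(r_\infty)$ and $r_1^2=o(r_\infty)$. Now (\ref{width}) gives (\ref{key}) with $l=1$.
\end{itemize}
By (\ref{rec}) and (\ref{key}),
\begin{equation}\label{surplus}
\theta s^{2b-4}\,w\,\omega_i\le5n\delta^2.
\end{equation}
Moreover $\delta\ge r_\infty^b$, so $1/n\le D=o(\delta)$.

P2 now uses the second test, with $\zeta=y_i$, with probability
\[\pi=\min\big(1,\ 2^{b+1}(2^a\rho_j^a+D)/\delta\big),\]
and the first test otherwise. Put $v=y_i'-y_i$. By (\ref{mono}), the payoff is at most
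\[-D+\pi\big(|v|-2^{-b-1}\delta\big)+C\mcE.\]
The middle term is at most $\mcE$ unless $2^{-b-1}\delta<|v|<|y_i|/2$. In that range $|y_i|$ is much larger than $D$, so $|y_i|\le32w$, and (\ref{breg}) gives
\[b_\chi(y_i,y_i')\ge\frac{c\,|v|\,\delta}{w\log n}.\]
On the other hand, $\rho_j^a\le s^a\eta$ and $a\le2b-4$, so $\pi\delta\le Cs^{2b-4}D$. Together with (\ref{surplus}), this yields
\[\pi|v|\le\frac{C\log n}\theta\cdot\frac{nD}{\omega_i}\,b_\chi(y_i,y_i').\]
As $\theta$ is a positive power of $n$, (\ref{claim}) follows. This completes the proof of Theorem \ref{t3}. \eproof

\section{Remarks}

\subsection{Comments on the proof of Theorem \ref{t1}.}
The complexity of $h_T$ grows with $T$, and Theorem \ref{t3} shows that this is unavoidable. Semialgebraic functions of bounded complexity have only finitely many possible exponents, all rational, whereas in Theorem \ref{t3} the numbers $\alpha_T$ converge to an irrational limit. Correspondingly, in that game P1 approaches the optimal exponent by using longer and longer chains of leaks.

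\subsection{The error term uniformly in the prior.}
The function $h_T$ is semialgebraic jointly in $n$ and $p$, and the estimates of Proposition \ref{papprox} are uniform in $p$. Therefore the proof of Theorem \ref{t1} applies equally to $\max_pe_k(p)$ and $\max_p\bar e_n(p)$.

\subsection{Games with signals.}
With imperfect monitoring the error term can be of larger order than $k^{-1/2}$; see \cite{Mer}. Our proof averages the inequalities (\ref{level}) by means of the convexity of $\mcR$, which holds because P2's action does not affect what he learns. We do not know whether Theorem \ref{t1} extends to general signals.

\subsection{Finer asymptotics.}
Theorem \ref{t1} does not determine the factor $k^{o(1)}$. Zamir's examples \cite{Zam} of order $(\log k)/k$ show that this factor can be unbounded. We also leave open the exact description of the set of exponents, and the least number of states for which an irrational exponent occurs.

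\end{document}
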